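% Claude. Autonomous unpublished manuscript
\input harvmac
\input amssym

\def\L{\Lambda}
\def\g{{\frak g}}
\def\fu{{\frak u}}
\def\fn{{\frak n}}
\def\ia{{\frak a}}
\def\ib{{\frak b}}
\def\ic{{\frak c}}
\def\C{{\bf C}}
\def\cE{{\cal E}}
\def\cH{{\cal H}}
\def\cI{{\cal I}}
\def\cM{{\cal M}}
\def\cV{{\cal V}}
\def\Qb{\overline Q}

\Title{}{\vbox{
\centerline{On the Exact Glueball Relation of ${\cal N}=1$}
\smallskip
\centerline{Supersymmetric Gauge Theories}}}

\noindent
We show that in pure ${\cal N}=1$ supersymmetric gauge theory with any simple gauge group the point--split glueball operator obeys $S^h=\L^{3h}$ with no $\Qb$--exact remainder. For $SU(N)$ this lowers the exponent in $(S^N-\L^{3N})^N=0$ from $N$ to $1$. We also find the leading form of the lower powers of $S$, and derive the classical chiral ring for all simple groups at once.

\Date{}
\baselineskip14pt

The chiral ring of pure ${\cal N}=1$ supersymmetric gauge theory, whose structure was brought out by Cachazo, Douglas, Seiberg and Witten [1], has lately reappeared in the holomorphic twist [2] and in an approach to the mass gap [3]. Its basic relation is [1,4]
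$$S^h=\L^{3h}+\{\Qb_{\dot\alpha},\Xi^{\dot\alpha}\},\eqno(1)$$
where $S$ is the glueball operator, $h$ is the dual Coxeter number, and a group dependent constant has been absorbed in $\L$. It was left open in [1] which polynomial in $S$ vanishes as an operator, and not only modulo $\Qb$--exact terms. For $SU(N)$, Matone and Mazzucato [5] defined $S^N$ by point splitting and, using the classical nilpotency of the last term of (1), argued that
$$(S^N-\L^{3N})^N=0.\eqno(2)$$
More recently Xu [3] has argued that the finite part of the point--split product satisfies (1) with a single supercharge in the last term.

Here we will show that this term is absent. For any simple gauge group $G$ and any pairwise distinct Euclidean points $x_i$ we find, as $\epsilon\to0$,
$$S(\epsilon x_1)\cdots S(\epsilon x_h)=\L^{3h}+O\big(|\ln\epsilon|^{-2\kappa/3}\big),\eqno(3)$$
in every correlation function whose other insertions stay away from the origin. The number $\kappa>0$ is the lowest eigenvalue of an explicit finite matrix. The point--split operator therefore satisfies
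$$S^h-\L^{3h}=0,\eqno(4)$$
and every polynomial relation for $S$, in particular (2), is a multiple of (4). For $k<h$ the product of $k$ factors has a finite limit, whose leading form is given in Eq.(24).

Let us first recall the classical ring. Denote by $X$ and $Y$ the two components of the gaugino $\lambda_\alpha$. They are odd variables with values in the complexified Lie algebra $\g$, of rank $r$, and $S=(X,Y)$ up to normalization. The $\Qb$ variation of a covariant derivative of $\lambda_\beta$ is the bracket of $\lambda_\alpha$ with $\lambda_\beta$. Hence the exact polynomials are the invariants in the ideal $I$ generated by the components of $[X,X]$, $[X,Y]$ and $[Y,Y]$. The ring $A$ of invariants modulo $I$ is
$$A=\C[S]/(S^h).\eqno(5)$$
This was conjectured in [1] and proved in stages: for $SU(N)$ in [1], for the other classical groups and $G_2$ in [4,6], and for the remaining exceptional groups by Cederwall and Ferretti [7]. Kumar [8] gave a uniform proof that $S$ generates $A$. To our knowledge no uniform proof of $S^h=0$ or of $S^{h-1}\neq0$ has been given. We will supply one, because it also yields the class of every invariant, Eq.(23), which is needed to identify the operators $S^k$.

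This algebraic part is rigorous, given the published theorems quoted below. The passage from it to (3) is a field theory argument, and rests on three standard assumptions. First, operator products have a Wilson expansion. Its coefficients are the same in all vacua, obey the renormalization group equation, and at short distance are given by perturbation theory and small instantons. Second, composite operators can be renormalized preserving supersymmetry. Third, there are supersymmetric vacua obeying cluster decomposition, with $\langle S\rangle^h=\L^{3h}\neq0$ [9]. In these vacua the correlators of chiral operators at distinct points are constant, and so factorize. We will not need the value of any instanton integral.

We normalize the fields so that $1/g^2$ multiplies the whole action, which makes $S$ renormalization group invariant, and give $\lambda$ unit $R$--charge. For an operator of canonical dimension $\Delta$, the quantity $\Delta-{3\over2}R$ is a non--negative integer. It vanishes only for polynomials in the undifferentiated $\lambda$. In the expansion of $S(\epsilon x_1)\cdots S(\epsilon x_k)$, a term of net instanton number $m$ involves operators with $R=2k-2hm$. Up to logarithms, it scales with a power of $\epsilon$ not smaller than
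$$\Delta+3h|m|-3k=\big(\Delta-{\textstyle{3\over2}}R\big)+3h(|m|-m).\eqno(6)$$
Let $\cV_k$ be the space of gauge invariant polynomials of degree $2k$ in $\lambda$, of any spin, and let $\cI_k=\cV_k\cap I$. By (6), for $k<h$ only the operators in $\cV_k$ escape power suppression. For $k=h$ there is in addition $\L^{3h}$ times the identity. What happens to these terms is decided by their anomalous dimensions.

We write $dO/d\ln\mu=-\Gamma O$. At one loop the operators in $\cV_k$ are renormalized by self--energies and by gluon exchange between two of the $2k$ gauginos. An exchange gives the colour factor $T_i\cdot T_j$ times a Lorentz invariant spin matrix. The self--energies take the same form, since $\sum_iT_i=0$ on gauge invariants. For canonically normalized fields we thus have
$$\Gamma_{\rm can}={g^2\over16\pi^2}\sum_{i<j}(-T_i\cdot T_j)\big(-6P^{(0)}_{ij}+2P^{(1)}_{ij}\big),\eqno(7)$$
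where $P^{(s)}_{ij}$ projects the pair on spin $s$, and $T_i^2=h$. The two numbers are independent of the representation, so they can be read from the anomalous dimensions $-6C_F$ and $2C_F$ of the scalar and tensor quark bilinears [10].

In our normalization each operator carries an extra factor $g^{2k}$. Since $dg/d\ln\mu=-3hg^3/16\pi^2$ and $\sum_{i<j}(-T_i\cdot T_j)=kh$, this adds $6$ to both numbers in (7), and the spin zero term cancels. A pair of spin one is antisymmetric in colour. By the Jacobi identity, $-T_i\cdot T_j$ acts on $\wedge^2\g$ as $h/2$ times the projector on the adjoint representation. Therefore
$$\Gamma={hg^2\over4\pi^2}\,\cH+O(g^4),\qquad \cH=\sum_{i<j}\Pi_{ij},\eqno(8)$$
where $\Pi_{ij}$ projects the pair on adjoint colour and spin one. Pair Hamiltonians of this kind are familiar from the one--loop dilatation operators of [11]. The image of $\Pi$ is spanned precisely by the generators of $I$. So $\cH=\sum_nF_nF_n^\dagger$, where $F_n$ is multiplication by the $n$--th element of an orthonormal basis of these generators. It follows that on $\cV_k$
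$$\cH\geq0,\qquad \ker\cH=\cI_k^\perp.\eqno(9)$$
Hence $\cH$ is strictly positive on $\cV_h$ if and only if $A$ vanishes in this degree.

We now turn to the structure of $A$. Following Etingof and Kac [6], we impose $[X,X]=0$ and $[Y,Y]=0$ first. Let $B=\oplus_kB_k$ be the Grassmann algebra of $X$ modulo $[X,X]$. An abelian ideal of a Borel subalgebra will be identified with its set of roots $\ia$. The vector $v_\ia=\wedge_{\alpha\in\ia}e_\alpha$ generates an irreducible representation $V_\ia\subset\wedge^{|\ia|}\g$. Kostant's theorem [12] states that $B_k=\oplus_{|\ia|=k}V_\ia$, that the $V_\ia$ are pairwise inequivalent, and that each occurs only once in $\wedge^{|\ia|}\g$. Moreover $B_k$ is self--dual.

Let $\theta$ be the highest root, with $(\theta,\theta)=2$, and $\rho$ the Weyl vector, so that $(\rho,\theta)=h-1$. The affine Weyl group is generated by the reflections in the hyperplanes $(x,\alpha)\in h{\bf Z}$. Its elements $w$ label the alcoves, each of which contains one point $w\rho$. We call $w$ dominant if $w\rho$ is. In this case its length is $\ell(w)=\sum_{\alpha>0}\lfloor(w\rho,\alpha)/h\rfloor$, and $V_w$ denotes the representation of highest weight $w\rho-\rho$. The cohomology of $\fu=t\g[t]$ is [13]
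$$H^p(\fu)=\bigoplus_{w\ {\rm dominant},\ \ell(w)=p}V_w.\eqno(10)$$
It carries a second grading, by the total power of $t$, which we call energy. By Peterson's theorem, the dominant $w$ with $(w\rho,\theta)<2h$ correspond bijectively to the abelian ideals, through $\ia=\{\alpha:(w\rho,\alpha)>h\}$. We call such $w$ abelian. They have $V_w=V_\ia$ and $\ell(w)=|\ia|$, and they make up the part of (10) whose energy equals its degree. This part is the algebra $B$, with $X$ the ghost dual to $t\g$ [12]. We need two elementary facts about alcoves (cf.\ [12,14]).

(a) {\it Every dominant $w$ with $\ell(w)<h$ is abelian, and some dominant $w$ with $\ell(w)=h$ is not.} Indeed, $(2\rho,\theta)=2h-2$ shows that there are $2h-4$ roots with $(\gamma,\theta)=1$. They form $h-2$ pairs $\{\gamma,\theta-\gamma\}$. If $(x,\theta)>2h$, then $\theta$ contributes at least $2$ to the length of the alcove of $x$ and each pair at least $1$, so the length is at least $h$. Equality holds for $x=(h+\delta)\theta+\eta$. Here $\eta\perp\theta$ is small, generic and positive on the positive roots orthogonal to $\theta$, and $\delta>0$ is much smaller still.

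(b) {\it If $V_w$ occurs in $V_v\otimes\g$ and $v\neq w$, then the two alcoves are adjacent and the multiplicity is one.} Indeed, the multiplicity is at most that of the weight $w\rho-v\rho$ in $\g$, so this weight is a root. In terms of affine weights, $v^{-1}w\hat\rho=\hat\rho+\hat\gamma$ with $\hat\gamma$ a real root. Equality of the norms gives $\langle\hat\rho,\hat\gamma^\vee\rangle=-1$. Hence $-\hat\gamma$ is simple and $v^{-1}w$ is the corresponding simple reflection.

Let $B^X$ and $B^Y$ be the copies of $B$ built from $X$ and $Y$, and set
$$\cE_k=(B^X_k\otimes B^Y_k)^G,\qquad \cM_{p,k}=(B^X_p\otimes B^Y_k\otimes\g)^G.$$
By Kostant's theorem all the invariants of $B^X\otimes B^Y$ lie in $\cE=\oplus_k\cE_k$. A basis of $\cE_k$ is given by the components $s_\ia\in V_\ia\otimes V_\ia^*$ of
$${S^k\over k!}=\sum_{|\ia|=k}s_\ia.\eqno(11)$$
As an endomorphism of $\wedge^k\g$, the left hand side is the identity and $s_\ia$ is the orthogonal projector on $V_\ia$. The ring $A$ is the quotient of $\cE$ by the elements $(Z,[X,Y])$ with $Z\in\cM_{k,k}$.

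The main step towards $S^{h-1}\neq0$ is the following statement. {\it For $0\leq k\leq h-2$, every $U\in\cM_{k+1,k}$ can be written as}
$$U=Xf+[X,Z],\qquad f\in\cE_k,\quad Z\in\cM_{k,k},\eqno(12)$$
{\it and $f$ is uniquely determined by $U$.} To prove it, consider the representation $J=\g\oplus\C$ of the loop algebra $\g[t,t^{-1}]$ defined by
$$\xi(t)\cdot(y,c)=\big([\xi(1),y]+c\,\xi'(1),\,0\big).\eqno(13)$$
Filter the cochains of $\fu$ with values in $J$ by energy. The resulting spectral sequence converges, being dual to that of a filtration of the chains which is exhaustive and bounded below. Its first page is $H^*(\fu)\otimes J$. The $n$--th differential raises the degree by one and the energy by $n$, and the first differential is $(Z,f)\mapsto([X,Z]+Xf,0)$.

Now take the isotypic component of $V_\ib$, with $|\ib|=k\leq h-2$. By (b), only the alcove of $\ib$ and its neighbours contribute to the first page. By (a), all of these are abelian. Energy thus equals degree throughout, and the higher differentials vanish. Regarding $V_\ib^*$ as a summand of $B^Y_k$ and summing over $\ib$, we find that $\oplus_\ib{\rm Hom}_G(V_\ib,H^*(\fu,J))$ is the cohomology of
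$$0\longrightarrow\cM_{k-1,k}\longrightarrow\cM_{k,k}\oplus\cE_k\longrightarrow\cM_{k+1,k}\longrightarrow0.\eqno(14)$$
The first map has no component along $\cE_k$. So both the existence and the uniqueness in (12) follow if (14) is exact. For $k=0$ the complex reduces to the isomorphism $1\mapsto X$. Hence the trivial representation does not occur in $H^*(\fu,J)$, and it is enough to show that no $V_w$ does.

For this we use the reflection argument of Demazure; the cohomology of current algebras with values in evaluation modules was studied in general by Teleman [15]. Let $\fn$ be the span of the positive root vectors, and $\hat\fn=\fn\oplus\fu$. Let $\Sigma$ be the set of $x$ such that the weight $\rho-x$ occurs in $H_*(\hat\fn,J^*)$. For a dominant weight $\nu$, Kostant's theorem on $\fn$--homology [16] shows that the weight $-\nu$ occurs in the $\fn$--homology of an irreducible module only for the dual of the module $V(\nu)$ of highest weight $\nu$, and then only in degree zero. By the Hochschild--Serre sequence for $\fu\subset\hat\fn$, it follows that $\nu+\rho\in\Sigma$ if and only if $V(\nu)$ occurs in $H^*(\fu,J)$. In particular $\rho\notin\Sigma$.

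Let $e_i$, $i=0,\ldots,r$, be the Chevalley generators of $\hat\fn$, with weights $\alpha_i$ and $\alpha_0=-\theta$. Let $\fu_i$ be the span of the root spaces of $\hat\fn$ other than $\C e_i$. Both $\fu_i$ and $J^*$ are sums of finite dimensional representations of the $i$--th $sl_2$ extended by the Cartan subalgebra, and so is $H_*(\fu_i,J^*)$. Since $\fu_i$ is an ideal of codimension one, $H_*(\hat\fn,J^*)$ consists of the cokernel and the kernel of $e_i$ on this space, the weights of the kernel being shifted by $\alpha_i$. An irreducible summand of lowest weight $\eta$ thus contributes exactly two classes, of weights $\eta$ and $\eta-\langle\eta,\alpha_i^\vee\rangle\alpha_i+\alpha_i$. The two corresponding values of $x$ are exchanged by the reflection in the $i$--th wall of the fundamental alcove; for $i=0$ this uses $(\rho,\theta)=h-1$. Therefore $\Sigma$ is invariant under the affine Weyl group and contains no point $w\rho$. This proves (12).

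We next use (12) to build a linear form on $A$ which does not vanish on $S^{h-1}$. Write $\ia\succ\ib$ if $\ia$ is obtained from $\ib$ by adding one root. By (b), $\cM_{k+1,k}$ is the sum of the spaces $(V_\ia\otimes V_\ib^*\otimes\g)^G$ with $\ia\succ\ib$, each of dimension at most one. If $u_{\ia\ib}$ is the corresponding component of $XS^k/k!$, then
$$Xs_\ib=\sum_{\ia\succ\ib}u_{\ia\ib},\qquad (u_{\ia\ib},Y)=c_{\ia\ib}\,s_\ia,\qquad Ss_\ib=\sum_{\ia\succ\ib}c_{\ia\ib}\,s_\ia.\eqno(15)$$
Viewing $s_\ib$ as a projector and taking $v_\ia$ of unit norm, we have $c_{\ia\ib}=\sum_n\|s_\ib\,\iota_nv_\ia\|^2$, where $\iota_n$ is the contraction with an orthonormal basis of $\g$. The contraction removing the added root already gives $1$. So $c_{\ia\ib}>0$, and the $u_{\ia\ib}$ form a basis.

Let $\partial$ be the right derivative with respect to $Y$, so that $\partial S=X$. It does not preserve the relation $[Y,Y]=0$. However, by the multiplicity one property, an element of $\cE_{k+1}$ has a unique invariant lift to $B^X_{k+1}\otimes\wedge^{k+1}\g$. We differentiate the lift and then impose the relation. This defines $\partial:\cE_{k+1}\to\cM_{k+1,k}$, with
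$$\partial(Sf)=Xf+S\,\partial f,\qquad \partial s_\ia=\sum_{\ib\prec\ia}u_{\ia\ib}.\eqno(16)$$
The second formula is the $V_\ia$ component of $\partial S^{k+1}=(k+1)XS^k$.

For $k\leq h-2$, denote by $\pi U$ the element $f$ in (12), and set $D=\pi\partial$, with $D1=0$. The map $\pi$ preserves the summands of $B^Y$. Hence $\pi u_{\ia\ib}=d_{\ia\ib}s_\ib$ for some numbers $d_{\ia\ib}$, and $Ds_\ia=\sum_{\ib\prec\ia}d_{\ia\ib}s_\ib$. Substituting $\partial f=X\,Df+[X,Z]$ in (16) gives $\partial(Sf)=X(f+S\,Df)+[X,SZ]$, that is
$$D(Sf)=f+S\,Df,\qquad f\in\cE_k,\quad k\leq h-2.\eqno(17)$$
Let $|\ia|\leq h-1$, let $\ib\neq\ib'$ both precede $\ia$, and put $\ic=\ib\cap\ib'$. Taking $f=s_{\ib'}$ in (17) and comparing the coefficients of $s_\ib$, we get
$$c_{\ia\ib'}\,d_{\ia\ib}=d_{\ib'\ic}\,c_{\ib\ic}.\eqno(18)$$
Now define a linear form $\chi$ on $\cE_0\oplus\cdots\oplus\cE_{h-1}$ recursively, by
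$$\chi(1)=1,\qquad \chi(s_\ia)={d_{\ia\ib}\over c_{\ia\ib}}\,\chi(s_\ib),\qquad \ib\prec\ia.\eqno(19)$$
This does not depend on the choice of $\ib$. In fact, by induction and (18), the right hand side equals $\chi(s_\ic)\,d_{\ib\ic}d_{\ib'\ic}/(c_{\ia\ib}c_{\ia\ib'})$, which is symmetric in $\ib$ and $\ib'$. By (15), Eq.(19) says that
$$\chi\big((U,Y)\big)=\chi(\pi U),\qquad U\in\cM_{k+1,k},\quad k\leq h-2.\eqno(20)$$
The choice $U=[X,Z]$ shows that $\chi$ vanishes on all the $(Z,[X,Y])$, so it descends to $A$. The choice $U=Xf$ gives $\chi(Sf)=\chi(f)$. Thus $\chi(S^{h-1})=1$, and $S^{h-1}\neq0$ in $A$.

To obtain $S^h=0$, and the values of $\chi$, we combine two known results on the loop space $\Omega G$, with $G$ taken simply connected. Its cohomology has a basis of Schubert classes $\varepsilon^w$, of degree $2\ell(w)$, labelled by the dominant alcoves. It is also a polynomial ring $\C[p_1,\ldots,p_r]$, where the $p_i$ are suspensions of the generators of $H^*(G)$, and $p_1$ is the Schubert class of degree two. The first result is due to Kumar ([8], Theorems 2.2 and 2.8 of the arXiv version, with their proofs). There is a graded algebra homomorphism $\phi:H^*(\Omega G)\to\cE$ such that $\phi(\varepsilon^w)$ is a nonzero multiple of $s_\ia$ if $w$ is the alcove of $\ia$, and is zero if $w$ is not abelian. It sends $p_2,\ldots,p_r$ to zero in $A$, and can be rescaled so that $\phi(p_1)=S$.

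The second result is due to Lam and Shimozono ([17], Proposition 2.17). Let $\sigma\in H_2(\Omega G)$ be dual to $p_1$, and let $\sigma^*$ be the transpose of Pontryagin multiplication by $\sigma$. Then
$$\sigma^*\varepsilon^w=\sum_va^\vee_{i(v,w)}\,\varepsilon^v.\eqno(21)$$
The sum is over the dominant alcoves $v$ adjacent to $w$ with $\ell(v)=\ell(w)-1$. Here $i(v,w)$ is the node of the affine Dynkin diagram labelling the common wall, and $a^\vee_i$ is its dual Kac label. The operators $\sigma^*$ and $p_1$ obey the same commutation relation as $D$ and $S$ in (17); it is that of the dual graded graphs of [17].

Since $\sigma$ is primitive, $\sigma^*$ is a derivation. Since suspensions are primitive, $\sigma^*p_i=0$ for $i>1$. Hence $\sigma^*=\partial/\partial p_1$. Applying (21) $k=\ell(w)$ times extracts the coefficient of $p_1^k$ in $\varepsilon^w$, and we obtain
$$\phi(\varepsilon^w)={f_w\over k!}\,S^k\quad{\rm in}\ A.\eqno(22)$$
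Here $f_w$ is the sum, over the descending chains of adjacent dominant alcoves from $w$ to the fundamental one, of the product of the labels $a^\vee_i$. In particular $f_w>0$. By (a) there is a $w$ of length $h$ which is not abelian, and for it the left hand side of (22) vanishes. Thus $S^h=0$. Since the $\phi(\varepsilon^w)$ span $\cE$, this completes the proof of (5).

Eq.(22) also gives the class of each $s_\ia$. Let $e_\ia$ be the number of ways of building $\ia$ one root at a time through ideals. The label $i$ of the wall crossed when the root $\alpha$ is added depends only on $\alpha$. The reason is that adding two roots in either order gives a square of alcoves, whose opposite sides have the same label. So $f_w=e_\ia\prod_{\alpha\in\ia}a^\vee_{i(\alpha)}$. On the other hand, by the Chevalley formula [18], the coefficient of the class of $\ib\cup\{\alpha\}$ in the product of $p_1$ with the class of $\ib$ is $2/(\alpha,\alpha)$. By (15) no other abelian classes occur. Comparing $\phi(p_1^k)$ with (11), we find $k!\,s_\ia=e_\ia\,\phi(\varepsilon^w)\prod_{\alpha\in\ia}2/(\alpha,\alpha)$. As $2a^\vee_{i(\alpha)}/(\alpha,\alpha)$ is the Kac label $a_{i(\alpha)}$, the result is
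$$k!\,s_\ia=P_\ia\,S^k\quad{\rm in}\ A,\qquad P_\ia={e_\ia^2\over k!}\prod_{\alpha\in\ia}a_{i(\alpha)}.\eqno(23)$$

By (11), the $P_\ia$ must add up to $1$ for each $k<h$. For $SU(N)$ the ideals are Young diagrams, all $a_i$ equal $1$, and $P_\ia$ is the Plancherel measure. For $E_8$ there is a single ideal for $k\leq6$, with $P=1\cdot2\cdots k/k!=1$, and there are two for $k=7$, with $P=4/7$ and $P=3/7$.

We can now read off the kernel in (9). It lies in the span of the $s_\ia$, regarded as polynomials in $V_\ia\otimes V_\ia^*\subset\wedge^k\g\otimes\wedge^k\g$. These are orthogonal, with squared norm $\dim V_\ia$. For $k<h$ the kernel is the line representing the form $\chi(s_\ia)=P_\ia/k!$. It is spanned by
$$\Omega_k=k!\,\bigg(\sum_{|\ia|=k}{P_\ia^2\over\dim V_\ia}\bigg)^{-1}\sum_{|\ia|=k}{P_\ia\over\dim V_\ia}\,s_\ia,\eqno(24)$$
normalized so that $S^k-\Omega_k\in\cI_k$. For $k=h$ the kernel is zero, and we define $\kappa>0$ as the lowest eigenvalue of $\cH$ on $\cV_h$.

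With these results we can take the coincident limit. Let $k\leq h$ and choose an orthonormal basis $O_n$ of $\cI_k$. Each $O_n$ is classically of the form $\{\Qb_{\dot\alpha},\Xi_n^{\dot\alpha}\}$. We define the renormalized $O_n(\mu)$ as the variation of the renormalized $\Xi_n$, so that $\langle O_n(\mu)\rangle=0$ in a supersymmetric vacuum. For $k<h$ let $O_0(\mu)$ be the renormalized $\Omega_k$, and for $k=h$ let $O_0=\L^{3h}$. By (5) and (6), the Wilson expansion at the scale $\mu=1/\epsilon$ is
$$S(\epsilon x_1)\cdots S(\epsilon x_k)=C_0\,O_0(1/\epsilon)+\sum_nC_n\,O_n(1/\epsilon)+\ldots,\eqno(25)$$
where the dots vanish as a power of $\epsilon$. The coefficients depend on the $x_i$ and on $g^2(1/\epsilon)$. The $C_n$ start at tree level and so remain bounded, and for $k<h$ we have $C_0=1+O(g^2)$. The expectation value of (25) gives $C_0\langle O_0\rangle=\langle S\rangle^k$ up to power corrections. In particular $\langle O_0\rangle\neq0$, and for $k=h$ the coefficient $C_0$ equals $1$ up to power corrections.

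The derivative $dO_n/d\ln\mu$ has vanishing expectation value, so it contains no $O_0$. The $O_n$ therefore mix only among themselves. By (8) their mixing matrix is $hg^2\cH/4\pi^2+O(g^4)$, and by (9) $\cH$ has on $\cI_k$ a lowest eigenvalue $\kappa_k>0$, with $\kappa_h=\kappa$. Let $y_n(\mu)$ be the correlator of $O_n(\mu)$ with any fixed insertions away from the origin. As $\cH$ is Hermitian,
$${d\|y\|\over d\ln\mu}\leq\Big(-{h\kappa_kg^2\over4\pi^2}+O(g^4)\Big)\|y\|.$$
Asymptotic freedom gives $dg^2/d\ln\mu=-3hg^4/8\pi^2+O(g^6)$, so the integral of $g^4$ over $\ln\mu$ converges. Integrating, we obtain
$$\|y(\mu)\|\leq{\rm const}\cdot\big(g^2(\mu)\big)^{2\kappa_k/3}.\eqno(26)$$
Since $g^2(1/\epsilon)$ decreases as $1/|\ln\epsilon|$, Eqs.(25) and (26) with $k=h$ give Eq.(3). In a superconformal theory the exact terms of a chiral product vanish as a power of the distance [19]. Here they vanish logarithmically.

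For $k<h$, the identity $\cH\Omega_k=0$ shows that $dO_0/d\ln\mu$ is of order $g^4$. Hence $O_0(\mu)$ converges as $\mu\to\infty$ to a renormalization group invariant operator $S_k$. By (25) and (26), $S_k$ is the limit of the point--split product, whatever the relative positions of the points. It equals the renormalized polynomial (24) up to terms of order $g^2(\mu)$. The argument applies without change to the product of $S$ and $S_k$, and gives
$$\lim_{x\to0}S(x)S_k(0)=S_{k+1}(0)\quad(k\leq h-2),\qquad \lim_{x\to0}S(x)S_{h-1}(0)=\L^{3h}.\eqno(27)$$

If all the powers of $S$ are defined by iterating this limit, we have $S^{mh+k}=\L^{3hm}S_k$ for $0\leq k<h$, with $S_0=1$. Any polynomial in $S$ divisible by $S^h-\L^{3h}$ then vanishes as an operator. Conversely, a polynomial which vanishes as an operator has as roots the values of $\langle S\rangle$ in the $h$ vacua related by the discrete chiral symmetry, so it is divisible by $S^h-\L^{3h}$. Thus (4) is the minimal relation. The operators themselves, with no quotient by $\Qb$--exact terms, form the algebra $\C[S]/(S^h-\L^{3h})$. We make no claim about the simultaneous collision of more than $h$ points.

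Finally, let us note why (4) cannot be seen from Fermi statistics. At zero coupling $S^{nN}\neq0$ for $n<N$, so the exponent in (2) is the best possible one there. The improvement comes from summing the logarithms in (26), and the limit $\epsilon\to0$ does not commute with the expansion in $g$. For $SU(2)$ the rate is easily found. The only invariant of degree four is $S^2$, and $\cH$ counts the pairs of spin one among four spins coupled to a singlet. This gives $\kappa={9\over2}-{3\over2}=3$, so that
$$S(x)S(0)=\L^6+O\big(1/\ln^2|x\L|\big).\eqno(28)$$
For other groups we have shown only that $\kappa$ is positive, and it would be interesting to know how it behaves at large $h$.

\vskip 20pt
\centerline{\bf References}
\medskip

\item{[1]} F.~Cachazo, M.~R.~Douglas, N.~Seiberg and E.~Witten, JHEP {\bf 0212}, 071 (2002), hep-th/0211170.
\item{[2]} K.~Budzik, D.~Gaiotto, J.~Kulp, B.~R.~Williams, J.~Wu and M.~Yu, arXiv:2306.01039. B.~Li, K.~Liu and C.-M.~Chang, arXiv:2611.24160.
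\item{[3]} K.~Xu, arXiv:2612.20720.
\item{[4]} E.~Witten, hep-th/0302194.
\item{[5]} M.~Matone and L.~Mazzucato, hep-th/0307130.
\item{[6]} P.~Etingof and V.~Kac, math/0305175. P.~Etingof, math/0312452.
\item{[7]} M.~Cederwall and G.~Ferretti, arXiv:2311.12119.
\item{[8]} S.~Kumar, J.\ Amer.\ Math.\ Soc.\ {\bf 21}, 797 (2008), math/0412201.
\item{[9]} N.~M.~Davies, T.~J.~Hollowood and V.~V.~Khoze, J.\ Math.\ Phys.\ {\bf 44}, 3640 (2003), hep-th/0006011.
\item{[10]} See e.g.\ J.~A.~Gracey, Phys.\ Lett.\ B {\bf 488}, 175 (2000), hep-ph/0007171.
\item{[11]} N.~Beisert, Nucl.\ Phys.\ B {\bf 682}, 487 (2004), hep-th/0310252. N.~Beisert, G.~Ferretti, R.~Heise and K.~Zarembo, Nucl.\ Phys.\ B {\bf 717}, 137 (2005), hep-th/0412029.
\item{[12]} B.~Kostant, Topology {\bf 3}, Suppl.\ 2, 147 (1965); Invent.\ Math.\ {\bf 158}, 181 (2004).
\item{[13]} H.~Garland and J.~Lepowsky, Invent.\ Math.\ {\bf 34}, 37 (1976).
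\item{[14]} R.~Suter, Invent.\ Math.\ {\bf 156}, 175 (2004).
\item{[15]} M.~Demazure, Invent.\ Math.\ {\bf 33}, 271 (1976). C.~Teleman, Commun.\ Math.\ Phys.\ {\bf 173}, 265 (1995).
\item{[16]} B.~Kostant, Ann.\ Math.\ {\bf 74}, 329 (1961).
\item{[17]} T.~Lam and M.~Shimozono, Algebra Number Theory {\bf 1}, 451 (2007), math/0702090.
\item{[18]} B.~Kostant and S.~Kumar, Adv.\ Math.\ {\bf 62}, 187 (1986).
\item{[19]} See e.g.\ W.~Lerche, C.~Vafa and N.~P.~Warner, Nucl.\ Phys.\ B {\bf 324}, 427 (1989).

\end
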